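# Counting integral orbits of isotropic reductive groups outside a thin set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gorodnik and Paulin counted orbits of integral points, weighted by Siegel weights, for a reductive group **L** that is anisotropic over ℚ and has an open orbit on a flag variety. We remove the anisotropy hypothesis. Their formula holds, with a power saving, after deleting an explicit thin set. Nothing is deleted if **L** is anisotropic or the stabiliser is connected. For maximal parabolic subgroups we show that the deletion cannot be avoided. Our main theorem does not need an open orbit either. It gives a power-saving count of integral orbits of bounded height, outside a thin set, in every representation of a semisimple group that has a stable vector. No case analysis is used.

## 1. Introduction

### 1.1 Setting

Let $\mathbf G\subset \mathrm{GL}_N$ be a connected reductive $\mathbb Q$-group with no nontrivial $\mathbb Q$-characters. Let $\mathbf P=\mathbf{AMU}$ be a relative Langlands decomposition of a proper parabolic $\mathbb Q$-subgroup. It corresponds to a subset $I$ of a set $\Delta$ of simple $\mathbb Q$-roots. Put $\mathbf H=\mathbf{MU}$, $X=\mathbf G/\mathbf P$, and
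$$G=\mathbf G(\mathbb R)^0,\quad \Gamma=\mathbf G(\mathbb Z)\cap G,\quad H=\mathbf H\cap G,\quad A=\mathbf A(\mathbb R)^0,\quad \Lambda=\Gamma H/H .$$
The group $A$ acts on $G/H$ on the right. We write $\bar\xi\in X$ for the image of $\xi\in G/H$. The basic example is $G/H=\mathbb R^n\setminus\{0\}$, with $\Lambda$ the primitive vectors and $X=\mathbb P^{n-1}$.

For $a\in A$ put
$$a^{2\rho_P}=\det(\mathrm{Ad}\,a|_{\mathfrak u})=\prod_{\alpha\in\Delta\setminus I}\alpha(a)^{m_\alpha},\qquad \lfloor a\rfloor=\min_{\alpha\in\Delta\setminus I}\log\alpha(a).$$
Let $A^+=\{a:\lfloor a\rfloor\ge0\}$. For $T=(t_\alpha)$ let $A_T=\{a:0\le\log\alpha(a)\le t_\alpha\text{ for all }\alpha\in\Delta\setminus I\}$. Fix Haar measures on $G,H,A$, give $G/H$ the quotient measure, and write
$$c_\Gamma=\frac{\mathrm{vol}((\Gamma\cap H)\backslash H)}{\mathrm{vol}(\Gamma\backslash G)},\qquad da=c_A\prod_\alpha d\log\alpha(a).$$

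Throughout, $\mathbf L\subset\mathbf G$ is a connected reductive $\mathbb Q$-subgroup with no nontrivial $\mathbb Q$-characters, $L$ is an open subgroup of $\mathbf L(\mathbb R)\cap G$, and $\Gamma_L=\Gamma\cap L$. The condition on characters says exactly that $\Gamma_L\backslash L$ has finite volume. We normalise this volume to be $1$.

To define Siegel weights we use the condition

**(O)** $\mathbf{LP}$ is Zariski open in $\mathbf G$, and $(\mathbf L\cap\mathbf P)^0\subset\mathbf H$.

Under (O), the group $\mathbf L\cap\mathbf P$ has finite image in $\mathbf P/\mathbf H$. So, with $S=L\cap H$, the map $(lS,a)\mapsto laH$ is an open embedding of $L/S\times A$ in $G/H$. Write $a_\xi$ for the $A$-coordinate of $\xi$.

The measure of $G/H$ restricts to $d\dot l\cdot a^{2\rho_P}da$ for an invariant measure $d\dot l$ on $L/S$. This fixes Haar measures on the stabilisers $L_\xi$. The *Siegel weight* is
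$$\mathrm{wt}(\xi)=\mathrm{vol}((\Gamma\cap L_\xi)\backslash L_\xi)\in(0,\infty].$$
It agrees with the weight $w'$ of [GP]. For a $\Gamma_L$-invariant set $Z\subset X(\mathbb Q)$ put
$$N_Z(T)=\sum_{[\xi]\in\Gamma_L\backslash(\Lambda\cap LA_TH/H),\ \bar\xi\notin Z}\mathrm{wt}(\xi).$$

### 1.2 Previous results

Gorodnik and Paulin [GP, Theorem 5] proved that, for some $\delta>0$ and with $Z=\emptyset$,
$$N_Z(T)=c_\Gamma c_A\prod_{\alpha\in\Delta\setminus I}\frac{e^{m_\alpha t_\alpha}}{m_\alpha}\,\bigl(1+O(e^{-\delta\min t_\alpha})\bigr).\tag{1}$$
They assume that $\mathbf L$ is **anisotropic over $\mathbb Q$**, that $\mathbf{LP}$ is open, and that the orbits in question are closed in a linear realisation of $\mathbf G/\mathbf H$. These hypotheses imply (O). Their proof uses the compactness of $\Gamma_L\backslash L$.

For isotropic $\mathbf L$ the cusps of $\Gamma_L\backslash L$ must be controlled. The most general results I know concern linear representations, that is, $X=\mathbb P^{n-1}$.

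- For prehomogeneous vector spaces, asymptotics are known in many cases, for instance by Siegel [Si], Davenport [Da], Sato–Shintani [SS] and Bhargava [Bh]. Extending work of Saito [Sa], Finis and Lapid [FL] proved convergence of the zeta function of every regular space, after removing the vectors of infinite weight. They determine the first pole and its residue for a restricted class of spaces.
- Without an open orbit, Bhargava's averaging method has been carried out for many coregular representations, for instance in [BS, La]. In the general framework of Bhargava–Shankar–Wang [BSW], the cusp estimate is reduced to combinatorial conditions that must be checked for each representation.

### 1.3 The exceptional set

Let $\lambda:\mathbb G_m\to\mathbf L$ be defined over $\mathbb Q$. It gives weight decompositions $\mathfrak g=\bigoplus\mathfrak g_j$ and $\mathfrak l=\bigoplus\mathfrak l_j$. Let $\mathbf P_\lambda\subset\mathbf G$ be the parabolic subgroup with Lie algebra $\mathfrak g_{\ge0}$, let $\mathbf U_\lambda$ be its unipotent radical, and let $\mathbf Q_\lambda=\mathbf L\cap\mathbf P_\lambda$. For $x\in X(\mathbb Q)$ put $C=\mathbf P_\lambda x$ and define
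$$\pi_{\lambda,x}:\mathbf L\times_{\mathbf Q_\lambda}C\to X,\qquad [l,z]\mapsto lz,$$
$$d(\lambda)=\sum_{j\le0}\dim(\mathfrak l/\mathfrak l_{\ge j}),\qquad d(\lambda,x)=\sum_{j\le0}\dim(T_xX/\mathfrak g_{\ge j}x).$$

**Definition.** The set $E$ consists of those $x\in X(\mathbb Q)$ for which some $\lambda$ satisfies one of the following:

1. $\pi_{\lambda,x}$ is not dominant;
2. $\pi_{\lambda,x}$ is dominant but not birational, and $d(\lambda,x)=d(\lambda)$.

A subset of $X(\mathbb Q)$ is *thin* [Se] if it lies in a finite union of *basic* thin sets. These are the sets of rational points of proper closed subvarieties, and the sets $f(Y(\mathbb Q))$ with $Y$ geometrically irreducible and $f:Y\to X$ dominant and generically finite of degree at least $2$. Lemma 2 shows that $E$ is thin and $\mathbf L(\mathbb Q)$-invariant.

### 1.4 Results

In Theorems A, B and D, the set $Z$ is any $\Gamma_L$-invariant thin set containing $E$. Implied constants may depend on $Z$.

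**Theorem A.** *There is $\delta>0$ with the following property. For every compact $\Omega\subset G/H$, every $C^1$ function $\phi$ supported in $\Omega$, and every $a\in A^+$,*
$$\int_{\Gamma_L\backslash L}\ \sum_{\xi\in\Lambda,\ \bar\xi\notin Z}\phi(l^{-1}\xi a^{-1})\,dl=a^{2\rho_P}\Bigl(c_\Gamma\int_{G/H}\phi+O_\Omega\bigl(\|\phi\|_{C^1}e^{-\delta\lfloor a\rfloor}\bigr)\Bigr).$$

Theorem A assumes neither anisotropy nor (O).

**Theorem B.** *Assume (O). Then (1) holds. If $\mathbf L$ is $\mathbb Q$-anisotropic, or if $\mathbf L\cap\mathbf P$ is connected, then (1) also holds with $Z=\emptyset$.*

**Theorem C.** *Assume (O), that $\mathbf P$ is maximal, and that the base point $e\mathbf P$ lies in $E$. Then for large $T$, the orbits with $\bar\xi\in E$ contribute to $N_\emptyset(T)$ at least a fixed positive multiple of the main term of (1). Their contribution may be infinite.*

Any rational point of the open orbit can be taken as base point by conjugating $\mathbf P$. So for maximal $\mathbf P$, formula (1) with $Z=\emptyset$ holds for all base points if and only if $E$ misses the open orbit.

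Now let $\mathbf G=\mathrm{SL}_n$, $X=\mathbb P^{n-1}$ and $L=\mathbf L(\mathbb R)$, with $n\ge2$. A nonzero vector is *stable* if its $\mathbf L$-orbit is closed and its stabiliser is finite. Choose homogeneous generators $f_i\in\mathbb Z[v_1,\dots,v_n]$, of positive degree, for the algebra of $\mathbf L$-invariants. Put $\mathrm{ht}(v)=\max_i|f_i(v)|^{1/\deg f_i}$.

**Theorem D.** *Suppose that a stable vector exists. Then for some $\delta>0$,*
$$\sum_{\substack{[v]\in\mathbf L(\mathbb Z)\backslash\mathbb Z^n\ \mathrm{stable}\\ \bar v\notin Z,\ \mathrm{ht}(v)\le B}}\frac1{|\mathrm{Stab}_{\mathbf L(\mathbb Z)}(v)|}=cB^n+O(B^{n-\delta}).$$
*Here $c\in(0,\infty)$ is the volume of a fundamental domain for $\mathbf L(\mathbb Z)$ in the set of real stable vectors of height at most $1$.*

The representation need not be coregular. For example, Theorem D covers forms of any degree at least $3$ in any number $m\ge2$ of variables.

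**Examples.**

(a) Let $\mathrm{SL}_2$ act on binary forms of degree $k\ge2$. For $\lambda\neq0$, the $\mathbf P_\lambda$-orbits are indexed by the order of vanishing $i$ at a rational point of $\mathbb P^1$. If $i=0$, the orbit is open and $d(\lambda,x)=0<d(\lambda)$. If $i=1$, then $d(\lambda,x)=d(\lambda)$ and $\pi_{\lambda,x}$ has degree $k$. If $i\ge2$, the map is not dominant. So $E$ is the set of forms with a rational linear factor.

(b) Let $q$ be a nondegenerate isotropic rational quadratic form in $n\ge5$ variables. Let $X$ be the quadric $q=0$, and let $\mathbf L$ be the special orthogonal group of a nondegenerate rational hyperplane. Off that hyperplane the stabilisers are forms of $\mathrm{SO}_{n-2}$, so (1) holds with $Z=\emptyset$. This is the situation of [GP, Corollary 3], where the hyperplane had to be anisotropic.

**Scope and sources.** We do not compute $\delta$, and explicit error terms are known in many individual cases. We also give no asymptotic for the points of $E$.

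The main new ingredient is the cusp estimate, Proposition 5. The division into cusp and main body follows Davenport and Bhargava. Deleting a thin set follows Peyre's form of Manin's conjecture [Pe]. Lemma 1 is a version of the Levi-movability criterion of Belkale–Kumar [BK] and Ressayre [Re], and a related non-negativity statement is central to [FL]. Lemma 4 uses the Gindikin–Karpelevich reduction to rank one. Section 4 uses Margulis's thickening argument, as in [KM, GP].

## 2. Geometry of the exceptional set

By the Bruhat decomposition, $C=\mathbf P_\lambda x$ contains a $\lambda$-fixed point. The fixed points in $C$ form one orbit of the centraliser of $\lambda$. Every $z\in C$ can be written $ux_0$ with $u\in\mathbf U_\lambda$ and $x_0$ fixed, and both can be taken rational if $z$ is. The variety $\mathbf L\times_{\mathbf Q_\lambda}C$ is smooth and geometrically irreducible.

Since $\mathbf P_\lambda$ preserves each $\mathfrak g_{\ge j}$, the number $d(\lambda,x)$ depends only on $\lambda$ and $C$. It equals minus the sum of the negative weights of $\lambda$ on $T_{x_0}X$. Likewise $d(\lambda)$ is minus the sum of the negative weights on $\mathfrak l$, which is also the sum of the positive ones. If $\lambda\ne0$ then $d(\lambda)>0$, because the centre of $\mathbf L$ contains no nontrivial split torus.

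**Lemma 1.** *If $\pi=\pi_{\lambda,x}$ is dominant, then $d(\lambda,x)\le d(\lambda)$. If equality holds, then $\pi$ is étale at $[e,x_0]$ for some $\lambda$-fixed point $x_0\in C$.*

*Proof.* By generic smoothness and equivariance, there is $z\in C$ with $\mathfrak lz+\mathfrak g_{\ge0}z=T_zX$. So for every $j\le0$ the map
$$\mathfrak l/\mathfrak l_{\ge j}\to T_zX/\mathfrak g_{\ge j}z$$
is onto. Summing dimensions gives the inequality.

If equality holds, all these maps are bijective. Hence so are the graded maps $\mathfrak l_j\to\mathfrak g_{\ge j}z/\mathfrak g_{\ge j+1}z$ for $j<0$. Write $z=ux_0$. As $u$ acts trivially on $\mathfrak g_{\ge j}/\mathfrak g_{\ge j+1}$, the graded maps at $x_0$ are bijective too. Thus $\mathfrak l/\mathfrak l_{\ge0}\to T_{x_0}X/T_{x_0}C$ is bijective, which means that $\pi$ is étale at $[e,x_0]$. ∎

**Lemma 2.** *The set $E$ is $\mathbf L(\mathbb Q)$-invariant and thin. It is empty if $\mathbf L$ is anisotropic. It contains no point whose $\mathbf L$-orbit is open and whose stabiliser is connected.*

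*Proof.* Invariance is clear. Every $\lambda$ is $\mathbf L(\mathbb Q)$-conjugate into a fixed maximal split torus of $\mathbf L$. So there are finitely many groups $\mathbf P_\lambda$ up to $\mathbf L(\mathbb Q)$-conjugacy, and each has finitely many orbits on $X$. Hence there are finitely many maps $\pi_{\lambda,x}$ up to $\mathbb Q$-isomorphism over $X$. The point $x$ is the image of the rational point $[e,x]$. In case 1 the image of $\pi_{\lambda,x}$ lies in a proper closed subvariety. In case 2 the map is generically finite by Lemma 1, and its degree is at least $2$. So $E$ is thin.

If $\mathbf L$ is anisotropic, then $\lambda=0$ and $\pi_{\lambda,x}$ is an isomorphism.

Suppose $\mathbf Lx$ is open. Then $\pi=\pi_{\lambda,x}$ is dominant. If $d(\lambda,x)=d(\lambda)$, then $\pi^{-1}(\mathbf Lx)$ is irreducible of dimension $\dim X$, so each of its $\mathbf L$-orbits is open. It is therefore the single orbit $\mathbf L/(\mathbf L_x\cap\mathbf Q_\lambda)$. The degree of $\pi$ is the finite index $[\mathbf L_x:\mathbf L_x\cap\mathbf Q_\lambda]$, which is $1$ if $\mathbf L_x$ is connected. ∎

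The case where $d(\lambda,x)=d(\lambda)$ and $\pi_{\lambda,x}$ is birational gives no thin set, so it needs a separate argument. We first fix notation.

Let $\mathbf P_0\subset\mathbf P$ be the minimal parabolic $\mathbb Q$-subgroup defining $\Delta$. Let $\mathbf T\supset\mathbf A$ be a maximal split torus in it, $\mathbf N$ its unipotent radical, and $\mathbf N^-$ the opposite group. Let $\mathfrak t=\mathrm{Lie}\,\mathbf T(\mathbb R)$, with closed positive chamber $\mathfrak t^+$. Let $\rho$ be the half-sum of the positive roots, with multiplicities, and $(\varpi_\beta)_{\beta\in\Delta}$ the basis dual to the simple coroots. Each $\varpi_\beta$ is nonnegative on $\mathfrak t^+$, which contains $\log A^+$.

Let $W$ be the relative Weyl group, with representatives in $\mathbf G(\mathbb Q)$. Let $w_I$ be the longest element of $W_I$, and $W^I$ the set of shortest representatives of $W/W_I$. Put $\mathbf N_w=\mathbf N^-\cap w^{-1}\mathbf Nw$. For $w\in W^I$ put
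$$x_w=w\mathbf P,\qquad C_w=\mathbf Nx_w,\qquad D(w)=\{\beta\in\Delta:ww_I\beta<0\}\supset I.$$
The map $u\mapsto wu\mathbf P$ identifies $\mathbf N_w$ with $C_w$, and $X(\mathbb Q)=\bigsqcup_{w\in W^I}C_w(\mathbb Q)$.

For a $\mathbb Q$-character $\chi$ of $\mathbf P$, let $\mathcal L_\chi$ be the line bundle on $X$ whose sections satisfy $f(gp)=\chi(p)f(g)$. Every line bundle on $X$ over $\mathbb Q$ has a positive power of this form. If $\mathcal L_\chi$ has a nonzero section, then $\chi$ is dominant.

**Lemma 3.** *Let $\lambda\in\mathfrak t^+$ be a nonzero cocharacter of $\mathbf L\cap\mathbf T$, and let $w\in W^I$. Suppose that $d(\lambda,x_w)=d(\lambda)$ and that $\pi=\pi_{\lambda,x_w}$ is birational. Then $\varpi_\beta(w^{-1}\lambda)>0$ for some $\beta\in\Delta\setminus D(w)$.*

*Proof.* Composing $\pi^{-1}$ with the bundle projection gives an equivariant rational map $F:X\dashrightarrow\mathbf L/\mathbf Q_\lambda$ over $\mathbb Q$. Its domain $X_0$ is $\mathbf L$-stable, and $X\setminus X_0$ has codimension at least $2$. Take $x_0$ from Lemma 1. A birational morphism that is étale at a point is an open immersion near that point. So $x_0\in X_0$ and $F(x_0)=e\mathbf Q_\lambda$.

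The anticanonical bundle $\mathcal K$ of $\mathbf L/\mathbf Q_\lambda$ is globally generated, and $\lambda$ has weight $-d(\lambda)$ on its fibre at $e\mathbf Q_\lambda$. The bundle $F^*\mathcal K$ and its sections extend to $X$. Hence $F^*\mathcal K^k\cong\mathcal L_\chi|_{X_0}$ for some $k\ge1$ and some dominant $\chi$. Regular functions on $X_0$ are constant, so the $\mathbf L$-linearisations of the two sides differ by a $\mathbb Q$-character of $\mathbf L$. They therefore agree. The weight of $\lambda$ on $\mathcal L_\chi$ at $x_0$ equals its weight at $x_w$, which is $-\chi(w^{-1}\lambda)$. Thus
$$\chi(w^{-1}\lambda)=k\,d(\lambda)>0.$$
It remains to show that $\chi(\beta^\vee)=0$ for $\beta\in D(w)$.

Let $\mathbf P'\supset\mathbf P$ be the standard parabolic subgroup of type $D(w)$. By the definition of $D(w)$, the element $ww_I$ conjugates $\mathbf N^-\cap\mathbf P'$ into $\mathbf N\subset\mathbf P_\lambda$. So $C=\mathbf P_\lambda x_w$ contains a dense open part of the fibre of $X\to\mathbf G/\mathbf P'$ through $x_w$. By homogeneity, each translate $lC$ contains a dense open part of every fibre that it meets.

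On the open set over which $\pi$ is an isomorphism, $F$ is constant along each $lC$. So $F$ is constant on a general fibre $\mathcal F$. Also $\mathcal F\setminus X_0$ has codimension at least $2$ in a general $\mathcal F$. Hence $\mathcal L_\chi$ is trivial on $\mathcal F$, and by homogeneity on $\mathbf P'/\mathbf P$. Therefore $\chi$ extends to a character of $\mathbf P'$, so it vanishes on the coroots of $D(w)$. ∎

## 3. The cusp

Choose a compact subgroup $K\subset\mathbf G(\mathbb A)$ with $\mathbf G(\mathbb A)=K\mathbf P_0(\mathbb A)$. Define $\mathcal H_0:\mathbf G(\mathbb A)\to\mathfrak t$ by $\chi(\mathcal H_0(kp))=\log|\chi(p)|_{\mathbb A}$ for all $\mathbb Q$-characters $\chi$ of $\mathbf P_0$.

Let $z\mapsto z_{\mathfrak a}$ be the projection of $\mathfrak t$ onto $\mathfrak a=\mathrm{Lie}\,A$ along the coroots of $I$. The forms $\rho_P$ and $\varpi_\beta$, for $\beta\notin I$, factor through it. Put $\mathcal H=(\mathcal H_0)_{\mathfrak a}$. Then $\mathcal H(gp)=\mathcal H(g)+\mathcal H(p)$ for $p\in\mathbf P(\mathbb A)$, and $\mathcal H$ vanishes on $\mathbf P(\mathbb Q)$ and on $\mathbf H(\mathbb A)$. Moreover
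$$\mathcal H_0(cg)=\mathcal H_0(g)+O(1)\quad\text{for $c$ in a fixed compact set.}\tag{2}$$
For $g\in\mathbf G(\mathbb R)$ and $x=\gamma\mathbf P$ with $\gamma\in\mathbf G(\mathbb Q)$, put $\mathcal H(g,x)=\mathcal H(g^{-1}\gamma)$. Here $g$ sits at the real place and $\gamma$ is embedded diagonally.

**Lemma 4.** *There is $\eta_0>0$ with the following property. Let $w\in W^I$, and let $\chi=0$ or $\chi=\eta_0\varpi_\beta$ with $\beta\notin D(w)$. Then for all $y\in\mathfrak a$ and $r>0$,*
$$\mathrm{vol}\{u\in\mathbf N_w(\mathbb A):|\mathcal H(wu)-y|\le r\}\ll_r e^{2\rho_P(y)-\chi(y)}.$$

*Proof.* For any $w\in W$, let $\mu_w$ be the image of the measure $e^{-\rho(\mathcal H_0(wu))}du$ on $\mathbf N_w(\mathbb A)$ under $u\mapsto\mathcal H_0(wu)$. We must show that the projection to $\mathfrak a$ of $e^{\rho-2\rho_P+\chi}\mu_w$ gives bounded mass to unit balls. By (2), the choice of representative of $w$ does not matter.

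*Factorisation.* For measurable $f\ge0$ on $\mathfrak t$, put $F_f=(fe^{-\rho})\circ\mathcal H_0$. Consider the usual intertwining integrals
$$J_wF(g)=\int_{\mathbf N_w(\mathbb A)}F(gwu)\,du.$$
They preserve left $K$-invariance and right $\mathbf N(\mathbb A)$-invariance. The roots of $\mathbf N_w$ sum to $w^{-1}\rho-\rho$, so a change of variables gives
$$J_wF_f=F_{f'},\qquad f'(z)=\int f(w^{-1}z+z')\,d\mu_w(z').$$
If the lengths of $w'$ and $w''$ add, then $\mathbf N_{w'w''}=(w''^{-1}\mathbf N_{w'}w'')\mathbf N_{w''}$. With compatible representatives and Haar measures, this gives $J_{w'w''}=J_{w'}J_{w''}$. Hence $\mu_{w'w''}=(w''^{-1}\mu_{w'})*\mu_{w''}$.

Take a reduced word $w=s_{\beta_1}\cdots s_{\beta_k}$ and put $w_j=s_{\beta_{j+1}}\cdots s_{\beta_k}$. Then $\mu_w$ is the convolution of the measures $w_j^{-1}\mu_{s_{\beta_j}}$. The roots $\alpha_j=w_j^{-1}\beta_j$ are the distinct indivisible positive roots that $w$ makes negative.

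*Rank one.* Let $\beta\in\Delta$, and let $\mathbf P_\beta$ be the standard parabolic subgroup of type $\{\beta\}$. For $u\in\mathbf N_{s_\beta}(\mathbb A)$, every $\mathbb Q$-character of $\mathbf P_\beta$ has absolute value $1$ on $s_\beta u$. So $\mathcal H_0(s_\beta u)\in\mathbb R\beta^\vee$.

Up to bounded factors, $e^{2\rho\circ\mathcal H_0}$ is an anticanonical height on $\mathbf P_\beta/\mathbf P_0$. This flag variety has Picard rank one over $\mathbb Q$. By Franke–Manin–Tschinkel [FMT] it has $O(B)$ rational points of height at most $B$, and none for small $B$. Since $\mathbf N_{s_\beta}(\mathbb A)/\mathbf N_{s_\beta}(\mathbb Q)$ is compact, (2) gives the same bound for the volume of $\{u:e^{2\rho(\mathcal H_0(s_\beta u))}\le B\}$. Thus $\mu_{s_\beta}$ is carried by a half-line $[t_0,\infty)\beta^\vee$, and
$$\mu_{s_\beta}([t,t+1]\beta^\vee)\ll e^{t\rho(\beta^\vee)}.$$

*Conclusion.* Now let $w\in W^I$. No $\alpha_j$ is in the span of $I$, so $\gamma_j=w_I\alpha_j$ is positive and not in that span. We have $2\rho_P-\rho=w_I\rho$ and $w_I\chi=\chi$. So after multiplication by $e^{\rho-2\rho_P+\chi}$, the $j$-th factor gives $[t,t+1]\alpha_j^\vee$ the mass
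$$O\bigl(\exp\bigl(t\,[\rho(\beta_j^\vee)-\rho(\gamma_j^\vee)+\chi(\gamma_j^\vee)]\bigr)\bigr).$$

We claim that $\rho(\gamma_j^\vee)\ge\rho(\beta_j^\vee)$, with equality exactly when $\gamma_j$ is simple. For a simple root $\beta$ we have $\rho(\beta^\vee)=\dim\mathfrak g_\beta+2\dim\mathfrak g_{2\beta}$, which depends only on the $W$-orbit of $\beta$. If $\gamma$ is positive, indivisible and not simple, choose $\beta\in\Delta$ with $\beta(\gamma^\vee)>0$. Then $s_\beta\gamma$ is a positive root of smaller height, and
$$\rho(\gamma^\vee)-\rho(s_\beta\gamma^\vee)=\beta(\gamma^\vee)\rho(\beta^\vee)>0.$$
The claim follows by induction.

For small $\eta_0$, the factors with $\gamma_j$ not simple therefore have finite total mass. If $\gamma_j$ is simple, then $\gamma_j\in D(w)\setminus I$, so $\chi(\gamma_j^\vee)=0$ and the factor gives bounded mass to unit segments. For these $j$, the vectors $(\alpha_j^\vee)_{\mathfrak a}=(\gamma_j^\vee)_{\mathfrak a}$ are linearly independent. So the projected convolution gives bounded mass to unit balls. ∎

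Let $\mathbf T_L$ be a maximal $\mathbb Q$-split torus of $\mathbf L$, with real Lie algebra $\mathfrak t_L$. For $\tau\in\mathfrak t_L$, let $d(\tau)$ be the sum of the positive eigenvalues of $\mathrm{ad}\,\tau$ on $\mathfrak l$. This extends the earlier definition.

**Proposition 5.** *There is $\eta>0$ such that for all $\tau\in\mathfrak t_L$, $a\in A^+$ and $r>0$,*
$$\#\{x\in X(\mathbb Q)\setminus E:|\mathcal H(e^\tau,x)-\log a|\le r\}\ll_r a^{2\rho_P}e^{d(\tau)-\eta|\tau|}.$$

*Proof.* By (2), the statement is unaffected by conjugating $\mathbf L$ by a fixed element of $\mathbf G(\mathbb Q)$. Using finitely many such conjugations, we may assume that $\mathbf T_L\subset\mathbf T$ and that $\tau$ lies in the rational polyhedral cone $\sigma=\mathfrak t_L\cap\mathfrak t^+$. It suffices to count all the rational points in a cell $C_w$ with $C_w(\mathbb Q)\not\subset E$.

Put $y=\log a$ and $\tau'=w^{-1}\tau$. For $u\in\mathbf N_w(\mathbb A)$,
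$$\mathcal H(e^{-\tau}wu)=\mathcal H(w\,e^{-\tau'}ue^{\tau'})-\tau'_{\mathfrak a}.$$
Choose a compact neighbourhood $\mathcal V$ of $e$ in $\mathbf N_w(\mathbb A)$ whose translates $\mathcal Vu$, for $u\in\mathbf N_w(\mathbb Q)$, are disjoint. As $\tau\in\mathfrak t^+$, the sets $e^{-\tau'}\mathcal Ve^{\tau'}$ lie in a fixed compact set. So by (2), the left side varies by $O(1)$ on each $\mathcal Vu$.

The number of points is therefore bounded by a constant times a volume. Changing variables and applying Lemma 4 at $y+\tau'_{\mathfrak a}$, we find that it is
$$\ll_r\exp\bigl(\mathrm{tr}(\tau'|\mathfrak n_w)+(2\rho_P-\chi)(y+\tau')\bigr)\le a^{2\rho_P}\exp\bigl(d_w(\tau)-\chi(w^{-1}\tau)\bigr).\tag{3}$$
Here $\chi$ is any form allowed in Lemma 4, we used $\chi(y)\ge0$, and
$$d_w(\tau)=-\mathrm{tr}(\tau'|\mathfrak u^-/\mathfrak n_w)=-\mathrm{tr}(\tau|T_{x_w}X/T_{x_w}C_w),$$
with $\mathfrak u^-$ opposite to $\mathfrak u$. The roots in $T_{x_w}C_w$ are positive, and those in the quotient are negative. Hence $d_w(\lambda)=d(\lambda,x_w)$ for every cocharacter $\lambda\in\sigma$.

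Both $d$ and $d_w$ are rational linear functions on $\sigma$. Consider
$$f(\tau)=d(\tau)-d_w(\tau)+\max_\chi\chi(w^{-1}\tau).$$
Let $\lambda\in\sigma$ be a nonzero cocharacter. The orbit $\mathbf P_\lambda x_w$ contains $C_w$, and hence a rational point outside $E$. So $\pi_{\lambda,x_w}$ is dominant, and $d_w(\lambda)\le d(\lambda)$ by Lemma 1. If equality holds, then $\pi_{\lambda,x_w}$ is birational, and Lemma 3 gives an allowed $\chi$ with $\chi(w^{-1}\lambda)>0$. In both cases $f(\lambda)>0$.

By density, $d-d_w\ge0$ on $\sigma$, and so $f\ge0$ on $\sigma$. The zero set of $f$ in $\sigma$ is defined by $d=d_w$ and by $\varpi_\beta(w^{-1}\tau)\le0$ for $\beta\notin D(w)$. It is a rational polyhedral cone with no nonzero rational point, so it is $\{0\}$. By continuity and homogeneity, $f(\tau)\ge\eta|\tau|$ on $\sigma$ for some $\eta>0$. Now take the best $\chi$ in (3). ∎

Let $\|g\|$ be the operator norm of $\mathrm{Ad}\,g$. For $R\ge1$, let $\mathcal F_R\subset\Gamma_L\backslash L$ be the set of cosets with no representative of norm at most $R$.

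**Corollary 6.** *There is $\eta'>0$ such that $\mathrm{vol}(\mathcal F_R)\ll R^{-\eta'}$ and, for compact $\Omega\subset G/H$ and $a\in A^+$,*
$$\int_{\mathcal F_R}\#\{\xi\in\Lambda\cap l\Omega a:\bar\xi\notin E\}\,dl\ll_\Omega R^{-\eta'}a^{2\rho_P}.$$

*Proof.* By reduction theory [Bo], $\mathbf L(\mathbb R)=\Gamma_L\Xi\mathfrak S$, with $\Xi\subset\mathbf L(\mathbb Q)$ finite and $\mathfrak S$ a Siegel set. Cutting its torus coordinate into bounded boxes covers $\mathfrak S$ by sets $\mathfrak S_\tau\subset e^\tau\mathcal C$ of volume $O(e^{-d(\tau)})$. Here $\mathcal C$ is compact and $\tau$ runs over part of a lattice in $\mathfrak t_L$. Only those $\tau$ with $1+|\tau|\gg\log R$ are needed to cover $\mathcal F_R$. Since $d(\tau)\gg|\tau|$, the volume bound follows.

Let $l\in\zeta\mathfrak S_\tau$ with $\zeta\in\Xi$, and let $\xi\in\Lambda\cap l\Omega a$. The group $\Gamma$ is bounded at the finite places, so (2) gives
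$$\mathcal H(e^\tau,\zeta^{-1}\bar\xi)=\log a+O_\Omega(1).$$
The fibres of $\Lambda\to X(\mathbb Q)$ have at most $[\Gamma\cap\mathbf P:\Gamma\cap\mathbf H]$ elements. This index is finite because $\mathbf P/\mathbf H$ is a split torus. Since $\zeta E=E$, Proposition 5 shows that $\zeta\mathfrak S_\tau$ contributes $O(a^{2\rho_P}e^{-\eta|\tau|})$. Sum over $\zeta$ and $\tau$. ∎

## 4. The main body

In this section $C$ denotes a large constant and $\kappa$ a small positive one. Both depend only on the groups and may change from line to line.

Let $\iota:\mathbf G'=\prod\mathbf G_i\to\mathbf G$ be the simply connected cover of the product of those almost $\mathbb Q$-simple factors of $\mathbf G$ that are not contained in $\mathbf P$. Each $\mathbf G_i$ is $\mathbb Q$-isotropic, so $G'=\mathbf G'(\mathbb R)$ has no compact factor. The other factors and the connected centre generate a normal subgroup $\mathbf G''\subset\mathbf H$.

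With $G''=\mathbf G''(\mathbb R)^0$ we have $G=\iota(G')G''$, and $G''$ acts trivially on $G/H$. Thus $G/H=G'/H'$, where $H'=\iota^{-1}(H)$. We regard $A$ as a subgroup of $G'$. We choose Haar measures on $G'$ and $H'$ whose quotient is the given measure on $G/H$.

Put $\Gamma_1=\prod_i(\iota^{-1}(\Gamma)\cap\mathbf G_i(\mathbb Q))$, a congruence subgroup. Let $q$ range over squarefree integers prime to a fixed, sufficiently divisible integer. Put
$$\Gamma_q=\ker(\Gamma_1\to\mathbf G'(\mathbb Z/q)),\qquad \Gamma_q^H=\Gamma_q\cap H'.$$
The group $\Gamma_q$ has index $O(q^C)$ in $\Gamma_1$. It is preserved by the conjugation action of $\Gamma$ on $G'$. By strong approximation and Lang's theorem, $\Gamma_1$ acts transitively on $X(\mathbb Z/q)$.

Let $\|f\|_k$ be the largest sup norm of a left-invariant derivative of $f$ of order at most $k$. We use the following form of exponential mixing. For some $k\ge1$, uniformly in $q$, in $a\in A^+$ and in $f_1,f_2\in C_c^\infty(\Gamma_q\backslash G')$,
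$$\mathbb E[f_1(\cdot\,a^{-1})f_2]=\mathbb Ef_1\,\mathbb Ef_2+O(e^{-\kappa\lfloor a\rfloor}\|f_1\|_k\|f_2\|_k),\tag{4}$$
where $\mathbb E$ is the invariant mean.

This follows from property $(\tau)$ [Cl]. That theorem says that on the mean-zero $L^2$ spaces of all congruence quotients of $\mathbf G_i(\mathbb R)$, each simple real factor is uniformly isolated from the trivial representation. By [KM, §2.4], the matrix coefficients of smooth vectors then decay exponentially, with uniform constants. Finally, $\Gamma_q\backslash G'$ is a product of such quotients, and $\log a$ has norm $\gg\lfloor a\rfloor$ in each factor.

**Proposition 7.** *Let $n_q$ be the number of $\Gamma_q$-orbits in $\Lambda$. Then $n_q\ll q^C$. For each such orbit $\Lambda'$, each $g\in G$, each $a\in A^+$ and each $C^1$ function $\phi$ supported in $\Omega$,*
$$\sum_{\xi\in\Lambda'}\phi(g^{-1}\xi a^{-1})=a^{2\rho_P}\Bigl(\frac{c_\Gamma}{n_q}\int\phi+O_\Omega\bigl((q\|g\|)^Ce^{-\kappa\lfloor a\rfloor}\|\phi\|_{C^1}\bigr)\Bigr).$$

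*Proof.* The bound on $n_q$ holds because $\iota(\Gamma_1)(\Gamma\cap G'')$ has finite index in $\Gamma$.

*Step 1.* We show that for $f\in C_c^\infty(\Gamma_q\backslash G')$,
$$\frac1{\mathrm{vol}(\Gamma_q^H\backslash H')}\int_{\Gamma_q^H\backslash H'}f(ha^{-1})\,dh=\mathbb Ef+O(q^Ce^{-\kappa\lfloor a\rfloor}\|f\|_k).\tag{5}$$
For a fixed lattice this is [GP, Proposition 9].

Let $\varepsilon>0$ be small. By reduction theory, all of $\Gamma_1^H\backslash H'$ outside a set of measure $O(\varepsilon)$ is represented by elements of norm at most $\varepsilon^{-C}$. Take a smooth $\theta_0\ge0$ on $H'$ that equals $1$ on this ball, has bounded derivatives up to order $k$, and is supported in norm $O(\varepsilon^{-C})$. Let a bar denote summation over $\Gamma_1^H$. Fix a smooth function $\omega$ on $[0,\infty)$ with $0\le s\omega(s)\le1$, and with $s\omega(s)=1$ for $s\ge1$. Put $\theta=\theta_0\,\omega(\bar\theta_0)$. Then $0\le\bar\theta\le1$, and $\bar\theta=1$ outside a set of relative measure $O(\varepsilon)$.

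Let $U^-$ be the real unipotent group opposite to $\mathbf U$. On the open set $H'\cdot AU^-$, Haar measure is $dh\,db$ for a smooth measure $db$ on $AU^-$. Let $\psi\ge0$ be a standard bump function of mass $1$ on the $\varepsilon$-ball of $AU^-$. Put
$$\Theta_0(hb)=\theta(h)\psi(b),\qquad \Theta(g)=\sum_{\gamma\in\Gamma_q\Gamma_1^H}\Theta_0(\gamma g).$$
The number of elements of $\Gamma_1$ in a norm ball grows polynomially, so $\|\Theta\|_k\ll\varepsilon^{-C}$. For bounded $F$, unfolding gives
$$\int_{\Gamma_q\backslash G'}F\Theta=\int_{\Gamma_q^H\backslash H'}\bar\theta(h)\int F(hb)\psi(b)\,db\,dh.$$

Apply this to $F=1$ and to $F=f(\cdot\,a^{-1})$. For $b$ in the support of $\psi$, the element $aba^{-1}$ is within $O(\varepsilon)$ of $e$. So $f(hba^{-1})=f(ha^{-1})+O(\varepsilon\|f\|_1)$. Now (4) gives (5) with error $O((\varepsilon+q^C\varepsilon^{-C}e^{-\kappa\lfloor a\rfloor})\|f\|_k)$. Take $\varepsilon$ to be a small constant times a small power of $e^{-\lfloor a\rfloor}$.

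*Step 2.* For $g'\in G'$ put
$$\hat\phi(g')=\sum_{\xi\in\Gamma_qH'/H'}\phi(g'^{-1}\xi a^{-1}),\qquad c_q=\frac{\mathrm{vol}(\Gamma_q^H\backslash H')}{\mathrm{vol}(\Gamma_q\backslash G')}.$$
Unfolding and (5) give
$$\begin{aligned}\int_{\Gamma_q\backslash G'} f\hat\phi&=a^{2\rho_P}\int_{G'/H'}\phi(zH')\int_{\Gamma_q^H\backslash H'}f(ha^{-1}z^{-1})\,dh\,d(zH')\\&=a^{2\rho_P}\Bigl(c_q\int f\int\phi+O_\Omega(q^Ce^{-\kappa\lfloor a\rfloor}\|f\|_k\|\phi\|_\infty)\Bigr).\end{aligned}\tag{6}$$

Every orbit $\Lambda'$ is the translate of $\Gamma_qH'/H'$ by some $\gamma\in\Gamma$. So the function $g\mapsto\sum_{\xi\in\Lambda}\phi(g^{-1}\xi)$ has mean $n_qc_q\int\phi$ on $\Gamma_q\backslash G'$. Its mean on $\Gamma\backslash G$ is $c_\Gamma\int\phi$. The two means agree because the function is $G''$-invariant. Hence $c_q=c_\Gamma/n_q$.

*Step 3.* With $\gamma$ as above, write $\gamma^{-1}g\in\iota(g')G''$. The sum to be estimated is $\hat\phi(g')$. Let $f$ be the $\Gamma_q$-periodisation of a nonnegative bump function of mass $1$ on $g'B_\varepsilon$, where $B_\varepsilon$ is the $\varepsilon$-ball of $G'$. Since $\gamma$ preserves $\Gamma_1$,
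$$|\Gamma_1\cap g'B_1g'^{-1}|=|\Gamma_1\cap gB_1g^{-1}|\ll\|g\|^C.$$
Thus $\|f\|_k\ll(\|g\|/\varepsilon)^C$.

Fix a compactly supported smooth $\phi_0\ge0$ equal to $1$ on a neighbourhood of $\Omega$. The mean value theorem gives
$$\Bigl|\hat\phi(g')-\int f\hat\phi\Bigr|\ll_\Omega\varepsilon\|\phi\|_{C^1}\int f\hat\phi_0.$$
Apply (6) to $\phi$ and to $\phi_0$, and choose $\varepsilon$ as in Step 1. ∎

**Proposition 8.** *For a thin set $Z$, and for $g\in G$ and $a\in A^+$,*
$$\#\{\xi\in\Lambda\cap g\Omega a:\bar\xi\in Z\}\ll_{\Omega,Z}\|g\|^Ca^{2\rho_P}e^{-\kappa\lfloor a\rfloor}.$$

*Proof.* We use Turán's second moment sieve. We may assume that $Z$ is a basic thin set. By [Se, §3.6] (see also [BL, §3]), there are $c<1$ and a set of primes of positive density on which $|Z\bmod p|\le c\,|X(\mathbb F_p)|$. For such $p$, let $u_p$ be the function on $X(\mathbb F_p)$ that equals $1$ on $Z\bmod p$, is constant elsewhere, and has mean zero. The functions $u_p$ are uniformly bounded.

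Discard finitely many bad primes, and take the first $m$ of those that remain. They are $O(m^2)$. With $\phi_0$ as above, our count is at most
$$\sum_{\xi\in\Lambda}\phi_0(g^{-1}\xi a^{-1})\Bigl(\frac1m\sum_pu_p(\bar\xi)\Bigr)^2.$$
By transitivity, every fibre of $\Lambda\to X(\mathbb Z/q)$ consists of the same number of $\Gamma_q$-orbits. Expand the square and apply Proposition 7, with $q=p$ for the diagonal terms and $q=pp'$ for the others. The main terms with $p\ne p'$ vanish. We obtain
$$O\bigl(a^{2\rho_P}\bigl(m^{-1}+(m\|g\|)^Ce^{-\kappa\lfloor a\rfloor}\bigr)\bigr).$$
Take $m$ to be a small power of $e^{\lfloor a\rfloor}$, rounded up. ∎

## 5. Proofs of the theorems

### Proof of Theorem A

Split $\Gamma_L\backslash L$ into $\mathcal F_R$ and its complement. On $\mathcal F_R$ use Corollary 6, which applies because $E\subset Z$. On the complement, sum Proposition 7 with $q=1$ over the orbits, and remove the points over $Z$ by Proposition 8. The total error is
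$$O_\Omega\bigl(a^{2\rho_P}\|\phi\|_{C^1}(R^{-\eta'}+R^Ce^{-\kappa\lfloor a\rfloor})\bigr).$$
Take $R=e^{\kappa\lfloor a\rfloor/(C+\eta')}$. ∎

### Proof of Theorem B

For $\psi\in C_c^1(L/S)$ and $f\in C_c^1(A)$, both nonnegative, put $\phi(lbH)=\psi(lS)f(b)$ and extend by zero. For every $\Gamma_L$-invariant set $\Lambda'\subset\Lambda\cap LAH/H$, unfolding gives
$$\int_{\Gamma_L\backslash L}\sum_{\xi\in\Lambda'}\phi(l^{-1}\xi a^{-1})\,dl=\Bigl(\int\psi\Bigr)\sum_{[\xi]\in\Gamma_L\backslash\Lambda'}\mathrm{wt}(\xi)f(a_\xi a^{-1}).\tag{7}$$
Fix $\psi$ of integral $1$. Use the coordinates $y_\alpha=\log\alpha(a)$ on $A$, and write $m\cdot y=\sum m_\alpha y_\alpha$.

Cut $A_T$ along the integer grid, and let $\mathcal B$ be the box with lowest corner $y$. Its translate to the origin has indicator function lying between two nonnegative functions of $C^1$ norm $O(1/\varepsilon)$, whose integrals differ by $O(\varepsilon)$. Apply Theorem A and (7), with $\varepsilon=e^{-\delta\min y_\alpha/2}$. This gives
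$$\sum_{[\xi]:\ a_\xi\in\mathcal B,\ \bar\xi\notin Z}\mathrm{wt}(\xi)=c_\Gamma\int_{\mathcal B}a^{2\rho_P}da+O\bigl(e^{m\cdot y-\delta\min y_\alpha/2}\bigr).$$
We may assume $\delta\le1$, and we have $m_\alpha\ge1$. Using $e^{-\delta\min y_\alpha/2}\le\sum_\alpha e^{-\delta y_\alpha/2}$, we see that the errors sum to $O(e^{m\cdot T-\delta\min t_\alpha/2})$. The main terms sum to $c_\Gamma c_A\prod_\alpha(e^{m_\alpha t_\alpha}-1)/m_\alpha$. This proves (1).

In the two special cases, Lemma 2 shows that $E$ misses the open orbit. So $N_E=N_\emptyset$. ∎

### Proof of Theorem C

The orbit of $e\mathbf P$ is open, so case 2 of the definition of $E$ holds for some $\lambda\ne0$. All rational points of $\mathbf P_\lambda\mathbf P/\mathbf P$ then lie in $E$. Write $e\mathbf P=ux_0$, with $u\in\mathbf U_\lambda(\mathbb Q)$ and $x_0$ fixed by $\lambda$. Put
$$U_\lambda=\mathbf U_\lambda(\mathbb R),\qquad \xi_0=u^{-1}H,\qquad \mathcal U=U_\lambda\xi_0\cong U_\lambda x_0 .$$

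Since $u\lambda(s)u^{-1}\in\mathbf P(\mathbb R)^0\subset AH$ for $s>0$, there is a homomorphism $\nu:\mathbb R_{>0}\to A$ with $\lambda(s)\xi_0\nu(s)=\xi_0$. The map $\Psi_s(\xi)=\lambda(s)\xi\nu(s)$ sends $v\xi_0$ to $\lambda(s)v\lambda(s)^{-1}\xi_0$ for $v\in U_\lambda$. So it preserves $\mathcal U$ and multiplies its invariant volume by $s^{d^+}$, where $d^+$ is the sum of the positive weights on $T_{x_0}X$. Since $d(\lambda,x_0)=d(\lambda)$,
$$\nu(s)^{2\rho_P}=\det(\lambda(s)|T_{x_0}X)=s^{d^+-d(\lambda)}.$$

*The direction of $\nu$.* By (O), some ample line bundle $\mathcal L_{\chi_0}$ has a nowhere vanishing $\mathbf L$-invariant section over the open orbit. As a rational section on $X$, it has a nonzero divisor of zeros. This divisor is $\mathbf L$-stable, is defined over $\mathbb Q$, and misses the open orbit. Since $\mathbf P$ is maximal, a multiple of it is the divisor of a section $f_0$ of an ample $\mathcal L_\chi$, defined over $\mathbb Q$. This section is $\mathbf L$-invariant because $\mathbf L$ has no nontrivial $\mathbb Q$-characters.

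As a function on $G/H$, it satisfies $f_0(laH)=\chi(a)f_0(eH)\ne0$. For $\xi\in\mathcal U$ we have
$$\chi(\nu(s))f_0(\xi)=f_0(\Psi_s\xi)\to f_0(\xi_0)\qquad(s\to0).$$
Taking $\xi=eH$ shows that $\chi(\nu(s))=s^b$ with $b\ge0$. If $b=0$, then $\nu$ is trivial and $f_0$ is constant on $\mathcal U$. In that case $a_\xi=e$ for all $\xi\in\mathcal U\cap LAH/H$.

*Counting.* Let $\mathcal V\subset LAH/H$ be a compact neighbourhood of $eH$ in $\mathcal U$. Let $\mathcal V'$ be a smaller compact neighbourhood, inside the interior of $\mathcal V$. The groups $U_\lambda$ and $U_\lambda\cap H$ are real points of unipotent $\mathbb Q$-groups, so they meet $\Gamma$ in cocompact lattices.

Let $v$ range over a bounded fundamental domain for $\Gamma\cap U_\lambda$ in $U_\lambda$. By unfolding, the average number of points of $(\Gamma\cap U_\lambda)H/H$ in $v\Psi_s\mathcal V'$ is a positive constant times $s^{d^+}$. For large $s$ all these sets lie in $\Psi_s\mathcal V$, because $\lambda(s)^{-1}v\lambda(s)\to e$ uniformly. So $\Psi_s\mathcal V$ contains $\gg s^{d^+}$ points of $\Lambda$ lying over $E$.

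Let $\mathcal W$ be a small compact neighbourhood of $e$ in $L$. Factor small elements according to $\mathfrak l=\mathfrak l_{>0}\oplus\mathfrak l_{\le0}$. This shows that $\lambda(s)\mathcal W\mathcal W^{-1}\lambda(s)^{-1}$ is covered by $O(s^{d(\lambda)})$ left translates of a fixed compact set. It therefore contains $O(s^{d(\lambda)})$ elements of $\Gamma_L$. So the image $\mathcal W_s$ of $\lambda(s)\mathcal W$ in $\Gamma_L\backslash L$ has volume $\gg s^{-d(\lambda)}$.

In (7), take $\phi\ge1$ on $\mathcal W^{-1}\mathcal V$, take $a=\nu(s)$, and let $\Lambda'$ consist of the points over $E$. Then $\mathcal W_s$ contributes
$$\gg s^{d^+-d(\lambda)}=\nu(s)^{2\rho_P}$$
to the left side.

If $b>0$, it follows that the exceptional orbits with $a_\xi$ at bounded distance from $\nu(s)$ have total weight $\gg\nu(s)^{2\rho_P}$. Choose $\nu(s)$ at a suitable fixed distance below the top of $A_T$.

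If $b=0$, restrict $\Lambda'$ to the points with $a_\xi=e$. Conjugation by $\lambda(s)^{-1}$ contracts a nontrivial unipotent element of $\Gamma_L$, so $\mathcal W_s$ leaves every compact set as $s\to\infty$. Hence infinitely many of these sets are pairwise disjoint. Each contributes $\gg1$, so the total weight is infinite. ∎

### Proof of Theorem D

Give $G/H=\mathbb R^n\setminus\{0\}$ Lebesgue measure. Then $c_\Gamma=1/\zeta(n)$ by Siegel's mean value formula. An element $a\in A^+$ acts as a scalar $b\ge1$, with $a^{2\rho_P}=b^n$ and $\lfloor a\rfloor\ge\log b$.

*A bounded set of representatives.* Consider the closed cone $\{v:|lv|\ge|v|\text{ for all }l\in L\}$. By Birkes's theorem [Bi], a real vector of height $0$ has $0$ in the closure of its real orbit. So $\mathrm{ht}$ vanishes on this cone only at $0$, and hence $|v|\ll\mathrm{ht}(v)$ on it. Stable real orbits are closed, so they meet the cone. By semialgebraic choice [vdD, Chapter 6], there is a bounded semialgebraic set $\mathcal R$ of representatives for the stable real orbits of height at most $1$.

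Fix a compact semialgebraic neighbourhood $\mathcal C$ of $e$ in $L$. For stable $v$ put
$$\phi(v)=\frac{\#\{l\in\mathcal C:l^{-1}v\in\mathcal R\}}{|L_v|\,\mathrm{vol}(\mathcal C)},$$
and put $\phi(v)=0$ otherwise. Finite fibres of a semialgebraic family have bounded size. So $\phi$ takes finitely many values, on semialgebraic sets, and it has bounded support.

For stable $v$, the integral $\int_L\phi(l^{-1}v)\,dl$ is $1$ if $\mathrm{ht}(v)\le1$, and $0$ otherwise. Hence the sum in Theorem D equals
$$\int_{\Gamma_L\backslash L}\ \sum_{v\in\mathbb Z^n\setminus\{0\},\ \bar v\notin Z}\phi(l^{-1}v/B)\,dl.\tag{8}$$
The group $\Gamma_L$ acts freely almost everywhere, so the same unfolding with Lebesgue measure gives $c=\int\phi<\infty$. Stable vectors form a nonempty Zariski open set, so $c>0$.

*Primitive vectors.* Put $\phi_j(v)=\phi(2^{-j}v)\mathbf 1_{1\le|v|<2}$ and $b_j=2^{-j}B$. Then $\phi(v/B)=\sum_{j\ge j_0}\phi_j(v/b_j)$ for a fixed $j_0$.

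The $\phi_j$ are uniformly bounded. Each is locally constant outside a real algebraic hypersurface of bounded degree. Within a fixed ball, the $\varepsilon$-neighbourhood of such a hypersurface has volume $O(\varepsilon)$, uniformly [Wo]. So $\phi_j$ lies between two functions supported in a fixed annulus, of $C^1$ norm $O(1/\varepsilon)$, whose integrals differ by $O(\varepsilon)$.

Apply Theorem A, with $\varepsilon$ a small constant times a small power of $1/b_j$. For some $\delta\in(0,1/2)$ and all $b_j\ge1$, the primitive vectors contribute
$$\zeta(n)^{-1}b_j^n\int\phi_j+O(b_j^{n-\delta})$$
to the $j$-th term of (8).

This also holds for $b_j<1$. Indeed, a stable integral vector $v$ has height at least $1$, so $|l^{-1}v|$ is bounded below uniformly. The contribution is therefore zero for small $b_j$. In the remaining bounded range it is $O(1)$, by Theorem A with $a=e$.

Summing over $j$, the primitive vectors contribute $\zeta(n)^{-1}cB^n+O(B^{n-\delta})$ to (8), for every $B>0$. Finally, replace $B$ by $B/k$ and sum over $k\ge1$. Since $n-\delta>1$, this gives $cB^n+O(B^{n-\delta})$. ∎
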